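# The power of the logarithm in the remaining case of the widths of $\ell_p$-balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** The orders of the Kolmogorov widths $d_n(B_p^N,\ell_q^N)$ have been known since the 1980s, except for $1\le p<2$, $q=\infty$. For $1<p<2$ and $n^{1+\epsilon}\le N\le n^A$ we prove
$$d_n(B_p^N,\ell_\infty^N)=n^{-1/2}(\log n)^{1-1/p+o(1)}.$$
The previous lower bound was $cn^{-1/2}$. We also show that the Euclidean Gelfand widths of a general class of structured sparsity models are determined by local metric entropy. This proves the Dirksen–Ullrich conjecture on Besov embeddings of small mixed smoothness for $q_0<p_0$, including the endpoint smoothness.

## 1. Known and new results

Let $N\ge 2n$, $L=\log(eN/n)$ and $1/p+1/q=1$. Put
$$w_q(n,N)=\min_{\operatorname{codim}E\le n}\ \max_{0\ne x\in E}\frac{\|x\|_q}{\|x\|_1}
=\min_{\dim V\le n}\ \max_{\|z\|_p\le1}\operatorname{dist}_\infty(z,V),$$
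where $E,V$ are subspaces of $\mathbb R^N$. The first expression is the Gelfand width of $B_1^N$ in $\ell_q^N$. The second, equal to it by duality, is $d_n(B_p^N,\ell_\infty^N)$.

Kashin, Gluskin and Garnaev [K2, G1, GG] completed the table of orders of Kolmogorov widths of $\ell_p$-balls, apart from $w_q$ with $q>2$; see [MR] for a recent account. This case is also the one-level case, with target exponent above 2, of the mixed-norm problem of Dirksen and Ullrich [DU]. The known estimates are
$$w_2\asymp\min\{1,\sqrt{L/n}\}\qquad\text{[K2, GG]},\tag{1}$$
$$cn^{-1/2}\le w_\infty,\qquad w_\infty\le C_An^{-1/2}\ \text{ if }N\le n^A\qquad\text{[K1, H]},\tag{2}$$
$$w_\infty\ge c\min\Big\{1,\sqrt{\tfrac{\log N}{n\log 2n}}\Big\}\qquad\text{[G2, A]}.\tag{3}$$
Intersecting the subspaces from (1) and (2) and applying Hölder's inequality gives
$$cn^{-1/2}\le w_q\le C_An^{-1/2}L^{1/q}\qquad(2<q<\infty,\ N\le n^A).\tag{4}$$
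In this range neither (3) nor the entropy bound $c(L/n)^{1-1/q}$ improves the lower estimate; compare [FPRU, §1.1]. We show that the upper estimate has the correct power of $L$.

**Theorem 1.** There is an absolute $c>0$ such that for all $N\ge2n$ and $2\le q\le\infty$,
$$w_q(n,N)\ge c\min\Big\{1,\ \frac{L^{1/q}}{\sqrt n\,\log^8(2L)}\Big\}.$$

Together with (4), this gives the formula in the abstract. Theorem 1 follows from the next result.

**Theorem 2.** There are absolute $c,k_0>0$ with the following property. Let $k\ge k_0$, $\log n\ge250\log^2k$ and $N\ge nk^{4k}$. For every subspace $V\subset\mathbb R^N$ of dimension at most $n$ there is $z\in\{0,\pm1\}^N$ with $k$ nonzero entries such that
$$\operatorname{dist}_\infty(z,V)\ge\frac{ck}{\sqrt n\,\log^7k}.$$

For $N\le n^A$, approximating the $k$ coordinates of $z$ one at a time gives error $C_Ak/\sqrt n$, by (2). Theorem 2 says that no subspace and no nonlinear choice of approximant does substantially better.

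Our other results concern Euclidean targets. Throughout, $|\cdot|$ is the Euclidean norm. Write $\mathbb R^N=\bigoplus_\beta\mathbb R^{d_\beta}$. Call a quasi-norm a *sparsity quasi-norm* if it depends only on the block norms $|x_\beta|$ and
$$\|x\|+\|y\|\le\|x+y\|\quad\text{whenever $x,y$ are supported on disjoint sets of blocks.}$$
Examples are weighted mixed norms of any depth with exponents at most 1, possibly over Euclidean blocks. Let $g_m$ be the Gelfand width of codimension $m$ of the unit ball $B$ in $\ell_2^N$. Let $\lambda_m$ be the infimum of those $\epsilon$ for which $B\cap\epsilon B_2^N$ can be covered by at most $e^m$ Euclidean balls of radius $\epsilon/10$.

**Theorem 3.** For every sparsity quasi-norm and every $m\ge1$,
$$g_{Cm}\le15\lambda_m,\qquad\lambda_{C'm}\le C'g_m.$$
Here $C$ is absolute and $C'$ depends only on the quasi-triangle constant.

The first inequality is a pointwise converse to Carl's inequality [HKV] for these spaces.

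**Theorem 4.** Let $1/p_0-1/p_1<r\le1/q_0-1/q_1$, and assume either

- (a) $0<q_0<p_0\le1$ and $p_0\le p_1\le q_1\le2$, or
- (b) $p_0=p_1=2$, $0<q_0\le1$ and $q_0<q_1\le2$.

Then the Gelfand numbers satisfy
$$c_m\big(\mathrm{Id}:S^r_{p_0,q_0}B([0,1]^d)\to S^0_{p_1,q_1}B([0,1]^d)\big)\asymp m^{-r}.$$

Dirksen and Ullrich [DU] proved this in case (b) below the endpoint. In the other cases their upper bounds contain powers of $\log\log m$, which they conjectured to be unnecessary. The analogue for entropy numbers is due to Mayer and Ullrich [MU].

**What remains open.** We do not remove the factor $\log^8(2L)$ in Theorem 1. We do not determine the orders for superpolynomial $N$, where even $w_\infty$ is unknown. We do not treat the boundary case $q_0=p_0$ of the conjecture in [DU].

**Plan of the proof of Theorem 2.** Suppose all $k$-sparse sign vectors are well approximated. We first replace the approximation scheme by a linear one, up to a remainder of very small factorization norm. We then test it on random sparse vectors correlated with a hidden coordinate $j$. Brouwer's theorem lets us choose the correlation proportional to the gradient that it produces, so boundedness of the error forces this gradient to be small. A jackknife estimate turns that into bounds on the singular values of the linear scheme. Their sum turns out to be smaller than its trace, a contradiction.

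In Sections 2–4, $c$ and $C$ denote positive absolute constants.

## 2. Three lemmas

We write $\mathrm{KL}$ for relative entropy. The first lemma uses a determinant extremal principle, in the spirit of Lewis's change of density.

**Lemma 5.** Let $a_1,\dots,a_N\in\mathbb R^n$ satisfy $\frac1N\sum_j a_ja_j^T=I$, and let $k\ge1$. For a probability vector $\nu$ put $\Sigma_\nu=k^{-3}I+\sum_j\nu_ja_ja_j^T$. There is a probability vector $\mu$ supported on $\{j:|a_j|^2\le2n\}$ such that:

1. $\|\mu\|_\infty\le2(3k^3)^k/N$.
2. For every probability vector $\nu\ll\mu$, the matrix $B_\nu=\Sigma_\mu^{-1/2}\Sigma_\nu\Sigma_\mu^{-1/2}$ has at most $12n(\mathrm{KL}(\nu\|\mu)+2)/k$ eigenvalues below $1/2$.

*Proof.* The set $\{j:|a_j|^2\le2n\}$ has at least $N/2$ elements. Among probability vectors on it, let $\mu$ minimize
$$\tfrac kn\log\det\Sigma_\mu+\log\|\mu\|_\infty .$$
The uniform vector has $\Sigma\preceq3I$, and always $\Sigma\succeq k^{-3}I$. This gives assertion 1.

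For $j\in\operatorname{supp}\mu$, compare $\mu$ with $(\mu-h\delta_j)/(1-h)$ and let $h\downarrow0$. This gives $\frac kn(n-\operatorname{tr}B_{\delta_j})+1\ge0$. Hence $\operatorname{tr}B_\nu\le n+n/k$.

Let $f=d\nu/d\mu$ and $m(y)=\mu(f>y)$. Then $\nu=\int_0^\infty m(y)\,\mu(\cdot\mid f>y)\,dy$. Minimality of $\mu$ and concavity of $\log\det$ give
$$\log\det B_\nu\ge-\frac nk\int_0^\infty m(y)\log\frac1{m(y)}\,dy .$$
Since $m\log(1/m)\le2m\log(1+y)+(1+y)^{-2}$, the integral is at most
$$2\mathbb E_\mu f\log(1+f)+1\le2\mathrm{KL}(\nu\|\mu)+3.$$
Thus the eigenvalues $x$ of $B_\nu$ satisfy $\sum(x-1-\log x)\le\frac nk(2\mathrm{KL}(\nu\|\mu)+4)$. Every term is nonnegative, and each term with $x<1/2$ exceeds $1/6$. ∎

For a function $\zeta$ on a product probability space, write $\zeta=\sum_d\zeta^{(d)}$ for its orthogonal Hoeffding decomposition by degree. The next lemma adapts Pisier's argument for the Rademacher projection [P].

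**Lemma 6.** Let $\zeta$ be a Hilbert-space-valued function on a finite product space $(\Omega^k,P^k)$, and let $\Delta\ge1$ be an integer. There is a function $\tilde\zeta$ such that
$$\|\tilde\zeta-\zeta^{(1)}\|_{L_2}\le4\Delta^22^{-\Delta}\|\zeta\|_{L_2},$$
and every value of $\tilde\zeta$ lies in $4\Delta^2$ times the absolutely convex hull of the values of $\zeta$.

*Proof.* Markov's inequality gives $|f'(0)|\le4\Delta^2\max_{[0,1/2]}|f|$ for polynomials of degree at most $\Delta$. By Hahn–Banach there is a signed measure $\tau$ on $[0,1/2]$, of total variation at most $4\Delta^2$, with $\int f\,d\tau=f'(0)$ for these polynomials.

Let $T_\rho$ be the averaging operator that keeps each coordinate with probability $\rho$ and resamples it otherwise. Then $T_\rho\zeta=\sum_d\rho^d\zeta^{(d)}$. Take $\tilde\zeta=\int T_\rho\zeta\,d\tau(\rho)$. ∎

For a finite matrix $R(x;j)$ with columns indexed by $j$, define the factorization norm
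$$\gamma(R)=\inf\{\max_x|u_x|\,\max_j|v_j|:\ R(x;j)=\langle u_x,v_j\rangle\}.$$
We use the following standard properties.

- It is a norm.
- It does not increase when rows are replaced by absolutely convex combinations of rows, or when columns are multiplied by numbers in $[-1,1]$.
- It bounds the trace norm of $R$ as an integral operator between the $L_2$ spaces of any two probability measures.

The third lemma is a higher-order jackknife; compare [ES].

**Lemma 7.** Let $P_j=g_jP$, $j\in J$, be probability measures on a finite probability space $(\Omega,P)$, with $g_j\le\Lambda$. Let $R(i,S;j)$ be a matrix with rows $(i,S)\in J\times\Omega^m$. For every integer $t\ge1$ there is a matrix $R^*(i,\omega;j)$, with $\omega\in\Omega^{16m}$, such that
$$\gamma(R^*)\le(33m\Lambda)^t\gamma(R)$$
and, for all $i,j$,
$$\mathbb E_{\omega\sim P_j^{16m}}\big|R^*(i,\omega;j)-\mathbb E_{S\sim P_j^m}R(i,S;j)\big|^2\le4^{-t}\|R\|_\infty^2 .$$

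*Proof.* Let $U(i,\omega;j)$ be the average of $R(i,S;j)$ over all ordered selections $S$ of $m$ distinct positions of $\omega$. Then $\gamma(U)\le\gamma(R)$. Fix $i,j$ and take Hoeffding decompositions under $P_j$. If $R_s$ is the symmetrization of $R$ in $S$, then
$$\|U^{(d)}\|_2^2=\frac{\binom md}{\binom{16m}d}\|R_s^{(d)}\|_2^2\le16^{-d}\|R_s^{(d)}\|_2^2 .$$

Let $E_l$ integrate the $l$-th coordinate of $\omega$ against $P_j$, and let $\mathcal N=\sum_l(1-E_l)$. This operator multiplies the degree $d$ part by $d$. Put
$$R^*=\prod_{u=1}^t(1-\mathcal N/u)\,U.$$
The product preserves degree 0 and annihilates degrees $1,\dots,t$. It multiplies degree $d>t$ by a number of modulus $\binom{d-1}t\le2^d$. This proves the error bound.

Finally, $E_lU(i,\omega;j)=\sum_sP(s)g_j(s)U(i,\omega^{l\to s};j)$. So $E_l$ increases $\gamma$ by a factor of at most $\Lambda$, and each $1-\mathcal N/u$ by at most $1+16m(1+\Lambda)\le33m\Lambda$. ∎

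## 3. Proof of Theorem 2

We may assume $\dim V=n$. Throughout, $k$ is sufficiently large. With $z$ ranging over the sign vectors with $k$ nonzero entries, put
$$\Phi=\max\{\sqrt k,\ \sqrt n\max_z\operatorname{dist}_\infty(z,V)\},$$
$$t=\lceil10\log k\rceil,\qquad\Delta=\lceil250\log^2k\rceil,\qquad\eta=4\Delta^2\Phi/k.$$
We shall prove $\eta\ge ct^{-3}$. This gives $\Phi\ge ck/\log^7k>\sqrt k$, and hence the theorem. Note that $\eta\ge k^{-1/2}$. We may assume $\eta\le1/4$.

### Step 1. The linear part

Write $V=\{(\langle u,a_j\rangle)_j:u\in\mathbb R^n\}$ with $\frac1N\sum a_ja_j^T=I$. Take $\mu$ from Lemma 5 and put $J=\operatorname{supp}\mu$, $\Sigma=\Sigma_\mu$. Since $N\ge nk^{4k}$,
$$n\|\mu\|_\infty\le k^{-10}.\tag{5}$$
From now on $i,j\in J$, and $\mathbb E_i,\mathbb E_j$ denote expectation under $\mu$.

For each $z$ choose $u_z$ with $|\langle u_z,a_j\rangle-\sqrt n z_j|\le\Phi$ in all $N$ coordinates, and with $u_{-z}=-u_z$. Then $|u_z|\le\Phi+\sqrt{nk/N}\le k/2$. Put $u_0=0$.

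Let $\Omega=J\times\{\pm1\}$, and let $P$ be the product of $\mu$ and the uniform sign. For $S=((i_l,\varepsilon_l))_{l\le k}\in\Omega^k$, put $z(S)=\sum_l\varepsilon_le_{i_l}$ if the $i_l$ are distinct, and $z(S)=0$ otherwise. Define
$$\zeta(S)=(u_{z(S)},-z(S)),\qquad b_j=(a_j,\sqrt n\,e_j),\qquad F(S;j)=\langle\zeta(S),b_j\rangle .$$
Then $|\zeta|\le k$, $|b_j|\le\sqrt{3n}$ and $|F|\le\Phi$.

The function $F$ is symmetric in the $k$ coordinates and odd under reversal of all signs. Its degree one part under $P^k$ is therefore
$$Y(S;j)=\sum_l\varepsilon_lX(i_l,j),\qquad X(i,j)=\mathbb E[\varepsilon_1F(S;j)\mid i_1=i].$$
We have $|X|\le\Phi$, and Bessel's inequality gives $\mathbb E_iX(i,j)^2\le\Phi^2/k$.

Let $\bar u_i=\mathbb E[\varepsilon_1u_{z(S)}\mid i_1=i]$. Let $\pi_i\ge3/4$ be the probability, given $i_1=i$, that the indices are distinct. Then
$$\langle\bar u_i,a_j\rangle=X(i,j)+\sqrt n\,\pi_i\mathbf 1_{i=j}.\tag{6}$$
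By (5), the last term has squared norm at most $k^{-10}$ in $L_2(\mu\otimes\nu)$, for every probability vector $\nu$. Also $\langle\bar u_i,a_i\rangle\ge\sqrt n/2$.

Define $T:L_2(\mu)\to\mathbb R^n$ by $Th=\Sigma^{1/2}\mathbb E_i\,h(i)\bar u_i$. Then
$$\|T\|_{HS}^2=k^{-3}\mathbb E_i|\bar u_i|^2+\mathbb E_i\mathbb E_j\langle\bar u_i,a_j\rangle^2\le3\Phi^2/k\le\eta^2k.\tag{7}$$
We identify a function $\vartheta:J\to[0,1]$ with its multiplication operator. The map $x\mapsto(\langle\Sigma^{-1/2}x,a_i\rangle)_i$ is a contraction from $\mathbb R^n$ to $L_2(\mu)$. Composing it with $T\vartheta$ and taking the trace gives
$$\|T\vartheta\|_{tr}\ge\mathbb E_i\,\vartheta(i)\langle\bar u_i,a_i\rangle\ge\tfrac12\sqrt n\;\mathbb E_i\vartheta.\tag{8}$$

Steps 2–4 prove the following.

**Claim.** For every $0<\xi\le t^{-2}$ there is $\vartheta:J\to[0,1]$ with $\mathbb E_i(1-\vartheta)\le Ct\xi$ such that $T\vartheta=T_1+T_2+T_3$, where
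$$\operatorname{rank}T_1\le Cn(t^2\xi+1/k),\qquad\|T_2\|_{HS}\le Ct\eta/\sqrt\xi,\qquad\|T_3\|_{tr}\le C\sqrt n/k.$$

### Step 2. A remainder of small factorization norm

Take $\tilde\zeta$ from Lemma 6. Call $S$ *bad* if $|\zeta^{(1)}(S)-\tilde\zeta(S)|>2^{-\Delta/2}$, and *good* otherwise. Then
$$P^k(\text{bad})\le16\Delta^4k^22^{-\Delta}\le k^{-2}.$$
Define
$$H(S;j)=\begin{cases}\langle\tilde\zeta(S),b_j\rangle,&S\text{ good},\\ Y(S;j)-k\Phi,&S\text{ bad},\end{cases}\qquad R=Y-H.$$
We have
$$|H|\le\eta k\ \text{ on good }S,\qquad-k^2\le H\le0\ \text{ on bad }S.\tag{9}$$
The good rows of $R$ equal $\langle\zeta^{(1)}-\tilde\zeta,b_j\rangle$, and the bad rows equal the constant $k\Phi$. Since $\log n\ge250\log^2k$,
$$\|R\|_\infty\le k^2,\qquad\gamma(R)\le2^{-\Delta/2}\sqrt{3n}+k^2\le\sqrt n\,e^{-80\log^2k}.\tag{10}$$

### Step 3. A fixed point

Fix $\xi$ and put $\kappa=\xi/\eta\le\sqrt k$. To every matrix $\phi$ on $J\times J$ we associate a matrix $W[\phi]$, as follows.

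*Tilted laws.* Put
$$v_j=\mathbb E_i\phi(i,j)^2,\qquad G(i,j)=\frac{1+\phi(i,j)^2}{1+v_j},\qquad\psi(i,j)=\frac{2\phi(i,j)}{1+v_j}.$$
For $0\le\rho\le1$, let $P_{j,\rho}$ be the probability measure on $\Omega$ with density $G(i,j)+\rho\varepsilon\psi(i,j)$ relative to $P$. Its index marginal does not depend on $\rho$. It is obtained from $P_j:=P_{j,1}$ by reversing the sign with probability $(1-\rho)/2$. The density of $P_j$ is
$$g_j(i,\varepsilon)=\frac{(1+\varepsilon\phi(i,j))^2}{1+v_j}.$$

*A coupling.* Draw $j\sim\mu$, and then $i_1,\dots,i_k$ independently from $G(\cdot,j)\mu$. Given $i_1,\dots,i_{l-1}$, the index $i_l$ has density
$$m_l(i)=\mathbb E[G(i,j)\mid i_1,\dots,i_{l-1}]$$
relative to $\mu$. Put $\theta_l(i)=\min\{1,1/m_l(i)\}$. Both $m_l$ and $\theta_l$ depend on $i_1,\dots,i_{l-1}$, but not on $j$ or on any signs.

Given $S\in\Omega^k$, form $\tilde S$ by sequential maximal coupling, as in [M]. Keep the $l$-th entry with probability $\theta_l(i_l)$. Otherwise replace it by an index with law proportional to $(1-m_l)_+\mu$ and a fresh uniform sign. Because $\min\{m_l,1\}+(1-m_l)_+=1$,
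$$\text{if }j\sim\mu\text{ and }S\sim P_{j,0}^k,\text{ then }\tilde S\text{ has marginal law }P^k.\tag{11}$$
Put $\hat H(S;j)=\mathbb E[H(\tilde S;j)\mid S]$, averaging only over the coupling, and define $\hat R$ likewise. Then
$$\hat H(S;j)=\sum_l\theta_l(i_l)\,\varepsilon_lX(i_l,j)-\hat R(S;j).\tag{12}$$

*The gradient.* Let $\partial_{l,i}f(S)=\frac12\big(f(S^{l\to(i,+)})-f(S^{l\to(i,-)})\big)$, and define
$$W[\phi](i,j)=\frac1k\sum_{l=1}^k\int_0^1\mathbb E_{S\sim P_{j,\rho}^k}\,\partial_{l,i}\hat H(S;j)\,d\rho .$$
By (9), $|W|\le k^2$. The map $\phi\mapsto W[\phi]$ is continuous. Indeed, $G>0$, so the $m_l$ are continuous in $\phi$. The replacement law is undefined only where $m_l\equiv1$, and the replacement probability tends to zero there.

By Brouwer's theorem on the cube $\|\phi\|_\infty\le\kappa k^2$, there is $\phi$ with
$$\phi=\kappa W[\phi].$$
Fix it, and write $W=W[\phi]$. Differentiating the product measure in $\rho$ and integrating gives
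$$\mathbb E_{P_{j,1}^k}\hat H(\cdot;j)-\mathbb E_{P_{j,0}^k}\hat H(\cdot;j)=k\,\mathbb E_i\,\psi(i,j)W(i,j)=\frac{2k}\kappa\cdot\frac{v_j}{1+v_j}.$$
Average over $j\sim\mu$. By (9), the first expectation is at most $\eta k$. By (9) and (11), the average of the second is at least $-\eta k-1$. Hence
$$\mathbb E_j\frac{v_j}{1+v_j}\le2\xi.\tag{13}$$

Put $\theta(i,S)=\frac1k\sum_l\theta_l(i)$ and $\bar\theta(i,j)=\mathbb E_{S\sim P_j^k}\theta(i,S)$. By (12),
$$W=\bar\theta X-K,\qquad K(i,j)=\mathbb E_{S\sim P_j^k}\bar R(i,S;j).\tag{14}$$
Here products of kernels are entrywise. The matrix $\bar R(i,S;j)$ is the average of $\partial_{l,i}\hat R$ over $l$, over $\rho$, and over the sign reversals that turn $P_j$ into $P_{j,\rho}$. Its rows are absolutely convex combinations of rows of $R$, with coefficients independent of $j$. So $\bar R$ satisfies the bounds (10).

Since $1-\theta_l\le(m_l-1)_+$, Jensen's inequality and (13) give
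$$\mathbb E_i\mathbb E_j(1-\bar\theta)\le\mathbb E_i\mathbb E_j(G-1)_+\le2\xi.$$
Let $\mu'$ be $\mu$ conditioned on $\{v_j\le1\}$. By (13), this event has probability at least $1/2$. Using $W=\phi/\kappa$, we obtain
$$\mathbb E_{\mu'}v_j\le8\xi,\qquad\mathbb E_{\mu\otimes\mu'}W^2\le8\eta^2/\xi,\qquad\mathbb E_{\mu\otimes\mu'}(1-\bar\theta)\le4\xi.\tag{15}$$

### Step 4. Conditioning on a sample

Put $\sigma=\sum_{u=0}^{t-1}(1-\bar\theta)^u$, so that $0\le\sigma\le t$. By (14),
$$X=\sigma W+\sigma K+(1-\bar\theta)^tX.\tag{16}$$
For independent $S^0,\dots,S^{t-1}\sim P_j^k$, the number $(\sigma K)(i,j)$ is the expectation of
$$\bar R(i,S^0;j)\sum_{u=0}^{t-1}\prod_{s=1}^u\big(1-\theta(i,S^s)\big).$$
This matrix has entries bounded by $tk^2$ and factorization norm at most $t\gamma(R)$. Apply Lemma 7 to it, with $m=tk$ and $\Lambda=4k^5$. Since $33m\Lambda\le k^7$, (10) gives a matrix $R^*$ with
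$$\gamma(R^*)\le tk^{7t}\gamma(R)\le\sqrt n/k.\tag{17}$$
For all $i,j$, it estimates $(\sigma K)(i,j)$ with mean square error at most $4^{-t}t^2k^4\le k^{-8}$.

Now draw $j\sim\mu'$ and then $\omega\sim P_j^{17tk}$. Use the first $16tk$ entries of $\omega$ as the argument of $R^*$, and write the result as $R^*_\omega(i,j)$. Split the remaining entries into $k$-tuples $\omega^1,\dots,\omega^t$, and put
$$\vartheta_\omega(i)=\prod_{s=1}^t\theta(i,\omega^s).$$
Given $j$, the mean of $\vartheta_\omega(i)$ is $\bar\theta(i,j)^t$. Consequently
$$\mathbb E\big[\vartheta_\omega^2(1-\bar\theta)^{2t}\mid j\big]\le\bar\theta^t(1-\bar\theta)^t\le4^{-t}.$$

Let $\nu_\omega$ be the conditional law of $j$ given $\omega$. Multiply (16) by $\vartheta_\omega$ and use (15), the last display, and the error bound for $R^*$. This gives
$$\mathbb E_\omega\|\vartheta_\omega(X-R^*_\omega)\|^2_{L_2(\mu\otimes\nu_\omega)}\le3\Big(\frac{8t^2\eta^2}\xi+k^{-8}+4^{-t}\Phi^2\Big)\le\frac{Ct^2\eta^2}\xi .\tag{18}$$
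Also, by (15),
$$\mathbb E_\omega\mathbb E_i(1-\vartheta_\omega)\le4t\xi.\tag{19}$$

Next we bound the information in $\omega$. We have $\mathbb E_P\sqrt{g_j}\ge(1+v_j)^{-1/2}$, and hence $\mathbb E_P(\sqrt{g_j}-1)^2\le v_j$. The inequality
$$x\log x-x+1\le C\log(e+x)(\sqrt x-1)^2$$
and the bound $g_j\le4k^5$ then give $\mathrm{KL}(P_j\|P)\le Ctv_j$. The mutual information of $j$ and $\omega$ is at most $17tk\,\mathbb E_{\mu'}\mathrm{KL}(P_j\|P)$. Since $\mu'\le2\mu$,
$$\mathbb E_\omega\mathrm{KL}(\nu_\omega\|\mu)\le\log2+Ct^2k\xi.\tag{20}$$

By Markov's inequality, we can fix $\omega$ for which the three quantities in (18)–(20) are at most four times the stated bounds. Write $\vartheta=\vartheta_\omega$ and $\nu=\nu_\omega$. Define $M:\mathbb R^n\to\mathbb R^n\oplus L_2(\nu)$ by
$$Mx=\big(k^{-3/2}\Sigma^{-1/2}x,\ (\langle\Sigma^{-1/2}x,a_j\rangle)_j\big).$$
Then $M^*M=B_\nu$.

The first component of $MT\vartheta$ has Hilbert–Schmidt norm at most $k^{-1/2}\le\eta$. The second has kernel $\vartheta(i)\langle\bar u_i,a_j\rangle$. By (6), (17) and (18),
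$$MT\vartheta=Z_2+Z_3,\qquad\|Z_2\|_{HS}\le Ct\eta/\sqrt\xi,\qquad\|Z_3\|_{tr}\le\sqrt n/k,$$
where $Z_3$ has kernel $\vartheta R^*_\omega$.

Let $Q$ be the spectral projection of $B_\nu$ onto $[1/2,\infty)$. The operator $M'=QB_\nu^{-1}M^*$ satisfies $M'M=Q$ and $\|M'\|\le\sqrt2$. Therefore
$$T\vartheta=(I-Q)T\vartheta+M'Z_2+M'Z_3 .$$
By Lemma 5 and (20), $\operatorname{rank}(I-Q)\le Cn(t^2\xi+1/k)$. This proves the Claim.

### Step 5. Summing the singular values

Apply the Claim with $\xi=2^{-r}t^{-2}$ for $0\le r\le r_1=\lfloor\log_2k\rfloor$. Let $\vartheta_*$ be the product of the resulting functions. Then $\mathbb E_i(1-\vartheta_*)\le C/t\le1/2$, so (8) gives
$$\|T\vartheta_*\|_{tr}\ge\sqrt n/4.$$

Multiplication by a function with values in $[0,1]$ preserves the three bounds in the Claim. Put $s_r=\lfloor C_1n2^{-r}\rfloor$ for $r\ge-1$, with a suitable $C_1\ge1$. For each $0\le r\le r_1$ we then have $T\vartheta_*=T_1+T_2+T_3$ with
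$$\operatorname{rank}T_1\le s_r,\qquad\|T_2\|_{HS}\le Ct^2\eta\,2^{r/2},\qquad\|T_3\|_{tr}\le C\sqrt n/k.$$
Hence the singular values of $T\vartheta_*$ with indices in $(s_r,s_{r-1}]$ sum to at most
$$\sqrt{s_{r-1}}\,\|T_2\|_{HS}+\|T_3\|_{tr}\le Ct^2\eta\sqrt n .$$
By (7), the first $s_{r_1}\le2C_1n/k$ singular values sum to at most $C\eta\sqrt n$. Since $s_{-1}\ge n$, all singular values have been counted. Thus
$$\sqrt n/4\le Ct^3\eta\sqrt n,$$
and $\eta\ge ct^{-3}$. ∎

## 4. Proof of Theorem 1

We have $w_q\ge w_\infty$. If $L$ is bounded by an absolute constant, the lower bound in (2) suffices. Otherwise put $k=\lfloor L/(5\log L)\rfloor\ge k_0$. Then $k^{4k}\le e^{4L/5}\le N/n$.

Suppose $\log n\ge250\log^2k$. The vector $z$ in Theorem 2 has $\|z\|_p=k^{1/p}$, so
$$w_q\ge\frac{ck^{1/q}}{\sqrt n\log^7k}\ge\frac{cL^{1/q}}{\sqrt n\log^8(2L)}.$$

If instead $\log n<250\log^2k$, then (3) gives $w_q\ge c\min\{1,\sqrt{L/n}/\log L\}$, which is stronger than required. ∎

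## 5. Proof of Theorem 3

**Upper bound.** Let $\epsilon$ be admissible in the definition of $\lambda_m$. Then $D=\epsilon^{-1}B\cap B_2^N$ has a $0.1$-net $\mathcal Z$ with at most $e^m$ points, each of norm at most $1.1$. For $z\in\mathcal Z$ put
$$S(z)=\{\beta:|z_\beta|^2\ge d_\beta/(400m)\}.$$
These blocks have total dimension at most $484m$. We first show:
$$\text{if }|x|\ge\epsilon\|x\|,\text{ then }|x_{S(z)}|^2\ge0.92|x|^2\text{ for some }z\in\mathcal Z.\tag{21}$$

Normalize $|x|=1$, so that $x\in D$. Let $x'$ be the restriction of $x$ to the blocks with $|x_\beta|^2\le d_\beta/(100m)$. Suppose $|x'|>0.2$. Apply independent random orthogonal maps to the blocks of $x'$, obtaining $x''\in D$. For a unit vector $y$, the variable $\langle x'',y\rangle$ is subgaussian with variance parameter at most $1/(100m)$. If $|x''-z|\le0.1$, then $\langle x'',z/|z|\rangle\ge\sqrt{0.03}$. This has probability at most $e^{-1.5m}$, contradicting the net property. Hence $|x'|\le0.2$.

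Choose $z\in\mathcal Z$ with $|x-z|\le0.1$. On each remaining block outside $S(z)$ we have $|x_\beta|\le2|x_\beta-z_\beta|$. So $|x_{S(z)^c}|^2\le0.04+0.04$, proving (21).

By the standard Gaussian concentration and net argument [BDDW], there is a matrix $A$ with $Cm$ rows such that
$$0.9|x|\le|Ax|\le1.1|x|$$
whenever $x$ is supported on some $S(z)$. Set $A$ equal to zero on blocks belonging to no $S(z)$.

Let $x\in\ker A$, and let $x^0$ be its restriction to those uncovered blocks. By (21), $|x^0|\le\epsilon\|x\|$. Decompose the rest greedily, as is customary in compressed sensing: $x^l$ is the restriction of the current remainder to a set $S(z)$ on which its Euclidean norm is largest.

Apply (21) to $x^l+x^{l+1}$. Either $|x^l+x^{l+1}|<\epsilon\|x^l+x^{l+1}\|$, or maximality gives $|x^l|^2\ge0.92(|x^l|^2+|x^{l+1}|^2)$. In both cases,
$$|x^{l+1}|\le0.3|x^l|+\epsilon\|x^l+x^{l+1}\|\qquad(l\ge1).$$
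Put $s=\sum_{l\ge2}|x^l|$. Summing, and using superadditivity separately for even and odd $l$, gives
$$s\le0.3(|x^1|+s)+2\epsilon\|x\|.$$
Since $Ax=0$, also $0.9|x^1|\le1.1s$. Thus $s\le6\epsilon\|x\|$ and $|x|\le15\epsilon\|x\|$.

**Lower bound.** Let $\alpha$ be the quasi-triangle constant, and let $E$ be a subspace attaining $g_m$. Take $\epsilon>60\alpha^2g_m$ and put $D=B\cap\epsilon B_2^N$. Apply the volume argument to the image of $D$ in $\mathbb R^N/E$, which has dimension at most $m$. It gives at most $e^{C'm}$ points $x_0\in D$ such that every $x\in D$ has the form
$$x=x_0+y/20+e,\qquad y\in D,\ e\in E.$$
Then $\|e\|\le3\alpha^2$, so $|x-x_0|\le\epsilon/20+3\alpha^2g_m\le\epsilon/10$. ∎

## 6. Proof of Theorem 4

Constants may now depend on the parameters of the embedding. The lower bound $cm^{-r}$ is in [DU, §7.2]. So is the wavelet reduction of the upper bound to the sequence embedding $X\to Y$, where
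$$\|x\|_X^{q_0}=\sum_{\beta\in\mathbb N_0^d}\big(d_\beta^{\,r-1/p_0}\|x_\beta\|_{p_0}\big)^{q_0},\qquad\|x\|_Y^{q_1}=\sum_\beta\big(d_\beta^{-1/p_1}\|x_\beta\|_{p_1}\big)^{q_1}.$$
Here $x_\beta\in\mathbb R^{d_\beta}$ and $d_\beta\asymp2^{\|\beta\|_1}$. Real and imaginary parts are treated separately.

Put $\delta=r-1/p_0+1/p_1>0$. On the levels with $d_\beta^\delta>m^r$ the embedding has norm at most $m^{-r}$, so we discard them. Define
$$n_\beta=\min\{d_\beta,m\},\qquad h_\beta=d_\beta/n_\beta,\qquad[y_\beta]_v=n_\beta^{-1/v}\|y_\beta\|_v.$$
Substitute $x_\beta=d_\beta^{-r}(n_\beta/m)^{1/q_0}h_\beta^{1/p_0+\delta}y_\beta$. The unit ball of $X$ becomes
$$B=\Big\{y:\sum_\beta\mathcal E_\beta(y_\beta)\le m\Big\},\qquad\mathcal E_\beta(u)=n_\beta h_\beta^{\delta q_0}[u]_{p_0}^{q_0}.$$
Since $1/q_0-r\ge1/q_1$,
$$\|x\|_Y^{q_1}\le m^{-rq_1}\sum_\beta\frac{n_\beta}m[y_\beta]_{p_1}^{q_1}.\tag{22}$$
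By the reverse Minkowski inequality, $B$ is the ball of a sparsity quasi-norm. Its blocks are single coordinates in case (a) and whole levels in case (b). We also note that
$$\mathcal E_\beta(u)\le m\quad\Longrightarrow\quad[u]_{p_0}\le1\ \text{ or }\ h_\beta=1.\tag{23}$$

*Covering $B$.* Round $y\in B$ towards zero to an integer point $\hat y\in B$. By (23),
$$|y_\beta-\hat y_\beta|^2\le\min\{d_\beta,\|y_\beta\|_{p_0}^{p_0}\}\le\mathcal E_\beta(y_\beta).$$
Hence $|y-\hat y|\le\sqrt m$.

For any $a>0$, the number of $u\in\mathbb Z^D$ with $\|u\|_{p_0}^{p_0}\le s$ is at most $e^{as}\big(\sum_{l\in\mathbb Z}e^{-a|l|^{p_0}}\big)^D$. Take $a=\log(eD/s)$ if $1\le s\le D$, and $a=D/s$ if $s>D$. The logarithm of the count is then at most $Cs\log(eD/s)$ or $CD\log(es/D)$, respectively.

Take $D=d_\beta$. In the two cases allowed by (23), these bounds are at most $Cn_\beta h_\beta^{\delta q_0}(s/n_\beta)^{q_0/p_0}$, because $q_0<p_0$. So for $e\le m$, at most $\exp(Ce)$ integer vectors $u$ satisfy $\mathcal E_\beta(u)\le e$. Moreover, every nonzero integer vector has
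$$\mathcal E_\beta(u)\ge n_\beta^{1-q_0/p_0}h_\beta^{\delta q_0}\ge d_\beta^{\,c}.$$
For a large constant $K$, the number of integer points in $B$ is therefore at most
$$e^{Km}\prod_\beta\ \sum_{u:\,\mathcal E_\beta(u)\le m}e^{-K\mathcal E_\beta(u)}\le e^{Km}\prod_\beta\big(1+Ce^{-d_\beta^{\,c}}\big)\le e^{Cm}.$$
Thus $\lambda_{Cm}\le10\sqrt m$. By Theorem 3, there is a subspace of codimension at most $Cm$ on which every $y\in B$ satisfies
$$\sum_\beta n_\beta[y_\beta]_2^2=|y|^2\le Cm.\tag{24}$$

*Returning to $Y$.* For $y\in B$ and $u=y_\beta$ we claim
$$[u]_{p_1}^{q_1}\le[u]_{p_0}^{q_0}+[u]_2^2.\tag{25}$$
In case (b) this follows from $q_0\le q_1\le2$. In case (a) there are two possibilities.

- If $[u]_{p_1}\le1$, then (23) gives $[u]_{p_0}\le1$. Hence $[u]_{p_1}^{q_1}\le[u]_{p_1}^{p_1}\le[u]_{p_0}^{p_0}+[u]_2^2$, which implies (25).
- If $[u]_{p_1}>1$, then (23) and Hölder's inequality give $[u]_{p_1}\le[u]_2$, which again implies (25).

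Combining (22), (24) and (25) gives $\|x\|_Y\le Cm^{-r}\|x\|_X$ on a subspace of codimension at most $Cm$. ∎
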